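\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{The}{Theorem}[section]
\newtheorem{Cor}[The]{Corollary}
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Rem}[The]{Remark}
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Def}[The]{Definition}

\def\proof{\vspace{2ex}\noindent{\bf Proof.} }
\def\endproof{\hfill $\diamond$\medskip}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\s}{{\mathfrak s}}
\newcommand{\spinc}{{\mathrm{Spin}}^c}
\newcommand{\ba}{{\mathbf a}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\Cone}{{\mathrm{Cone}}}

\title{Exact triangles in Floer theory and laminations of non-L-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\tableofcontents

\section{Introduction}

The surgery exact triangle of Seiberg--Witten--Floer theory was studied by
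Marcolli and Wang \cite{MW} and established for monopole Floer homology
in \cite{KMOS}. One of its main uses is to recognize {\em L-spaces}, the
rational homology spheres whose reduced Floer homology vanishes. We work
over $\F=\Z/2$ with Heegaard Floer homology, which is isomorphic to the
monopole theory \cite{KLT}. Thus $Y$ is an L-space when
$$ \dim \widehat{HF}(Y,\s)=1 \quad \hbox{for all } \s\in\spinc(Y). $$

An L-space has no co-oriented taut foliation \cite{KMOS}, \cite{OS1},
\cite{Bo}, \cite{KR}. The L-space conjecture \cite{BGW}, \cite{J3}
predicts a converse: an irreducible rational homology sphere which is
not an L-space should have such a foliation, and its fundamental group
should be left-orderable. This is known for Seifert fibered spaces
\cite{LS}, \cite{BGW} and for graph manifolds \cite{BC}, \cite{HRRW},
where the two sides can be determined separately and compared. In
Heegaard genus two, Li \cite{Li} builds a foliation from a left order. We
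know of no earlier construction that starts from the nonvanishing of
reduced Floer homology, on an arbitrary rational homology sphere, and
produces a geometric object of codimension one.

In this paper we give such a construction. Consider a cell decomposition
of $Y$ with one vertex. A {\em branching} is a choice of orientation for
some of the edges, such that the boundary of each face either contains
no oriented edge or runs over oriented edges in both directions. It is
{\em nontrivial} if some edge is oriented. A left order on a nontrivial
group $\pi_1(Y)$ gives a nontrivial branching, by orienting each
homotopically essential edge so that it is positive. The conjecture
therefore predicts that every such decomposition of a non-L-space has a
nontrivial branching.

We prove this prediction for all rational homology spheres (Theorem
\ref{branching}). We then show that, on every one-vertex triangulation
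of a non-L-space, some nontrivial branching comes from a co-oriented
lamination, transverse to the edges, with no compact leaves and with
connected complement (Theorem \ref{lamination}). Both results also hold
for every ideal triangulation of a knot complement in $S^3$, unless the
nonzero coefficients of the Alexander polynomial are $\pm1$ and alternate
in sign, as they do for knots with L-space surgeries \cite{OS5}.

Read in the other direction, the first result is a finite criterion for
$Y$ to be an L-space. Sign arguments of this kind were used to show that
certain known L-spaces have non-orderable groups \cite{BGW}, \cite{Gr},
\cite{LL}. The closest result is that of Levine and Lewallen \cite{LL},
who show that a Heegaard diagram whose generators all have the same sign
allows no nontrivial branching. We prove that the absence of nontrivial
branchings forces the Floer homology to be minimal, whatever the number
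of faces. The use of edge orientations to construct foliations is due to
Calegari \cite{Ca} and Dunfield \cite{Du}, and the passage from repeated
splitting to a lamination goes back to Gabai and Oertel \cite{GO}.

The main technique is to apply exact triangles to the double $Y\#-Y$,
whose Floer homology is the endomorphism algebra of $\widehat{HF}(Y)$.
Each edge $e$ doubles to a knot. The surgery formula for this knot
\cite{OS3}, \cite{Ze} gives two chain maps $v,h:A\to B$, and we let the
three cones
$$ \Cone(v), \qquad \Cone(h), \qquad \Cone(v+th) $$
play the roles of the three cases $e>1$, $e<1$, $e=1$ in an ordered group.
The exact triangles show that nonvanishing passes to at least one of the
cases. The adjunction inequality for the double of a face shows that it
never passes to a forbidden one. Finally, an edge whose sign is forced
can be deleted, and this allows us to go on splitting indefinitely.

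In the last Section we analyze the complement of the lamination. If two
explicit linear systems attached to the branching have only their obvious
solutions, the lamination extends to a taut foliation (Theorem
\ref{foliation}). We do not prove the L-space conjecture. What is missing
is a way to choose the decomposition so that this test is passed, and
Remark \ref{gap} shows that some choice is necessary.

\section{The doubles}

Throughout the paper $Y$ is a closed oriented rational homology
3-sphere. We describe the topology of the doubled manifolds and then
introduce the Floer complexes.

\subsection{Marked systems}

\begin{Def}
A marked system $(W,\ba)$ consists of a handlebody $W\subset Y$ and a
finite set $\ba$ of disjoint oriented arcs, properly embedded in
$N=Y\setminus {\rm int}\, W$. If $e$ is one more oriented arc in $N$,
disjoint from $\ba$, the three extensions of $(W,\ba)$ by $e$ are
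$$ (W,\ba\cup e), \qquad (W,\ba\cup -e), \qquad (W',\ba), $$
where $W'=W\cup\nu(e)$. In the last case we say that $e$ is level.
\end{Def}

Marked systems are considered up to isotopy. In particular, the ends of
the arcs can slide on $\partial W$.

Let $Z=\partial(N\times I)=N\cup -N$ be the double of $N$. An oriented
arc $a$ doubles to an oriented knot $K_a\subset Z$, and a parallel copy
of $a$ doubles to a longitude $\lambda_a$. This longitude does not depend
on the parallel copy, since a twist is cancelled by its mirror image. We
write $L$ for the link formed by the $K_a$ with $a\in\ba$.

\begin{Lem}\label{top}
Each $\lambda_a$ is torsion in the first homology of the exterior of $L$.
Surgery on $K_e$ with framing $\lambda_e$ gives the double $Z'$ of
$N'=Y\setminus{\rm int}\,W'$.
\end{Lem}

\proof
Let $H=N\setminus\nu(\ba)$, and let $P=\partial H\cap\partial N$, a
connected surface. The exterior of $L$ consists of two copies of $H$
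glued along $P$. Since $H$ is the complement of a handlebody in a rational
homology sphere, $H_1(H,\Q)$ is spanned by meridians of that handlebody.
These can be taken in $P$, hence $H_1(H,P;\Q)=0$. A multiple of a
parallel copy of $a$ therefore bounds a chain relative to $P$. The double
of this chain is bounded by a multiple of $\lambda_a$.

For the second statement, notice that $N\times I$ is obtained from
$N'\times I$ by attaching a 2-handle with cocore $e\times I$.
\endproof

Thus all our knots are rationally null-homologous, their linking numbers
vanish, and $\lambda_a$ is the rational longitude. Choose a surface $F_a$
in the link exterior with boundary $q_a\lambda_a$, where $q_a>0$.

Let ${\cal S}(W)$ be the set of $\spinc$ structures on $Z$ that extend
over $N\times I$. Let $T\subset N\times I$ be the trace of the surgery on
$K_e$, a cobordism between $Z$ and $Z'$. It contains a closed class
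$\hat F_e$, obtained by capping off $F_e$.

\begin{Lem}\label{spin}
The elements of ${\cal S}(W)$ are torsion, and ${\cal S}(W)$ is invariant
under adding $PD[K_e]$, for every arc $e$. Each $\s\in{\cal S}(W)$ has a
unique extension ${\mathfrak t}$ over $T$ with
$\langle c_1({\mathfrak t}),\hat F_e\rangle=0$. Restricting
${\mathfrak t}$ to $Z'$ gives a bijection
$$ {\cal S}(W)/\langle PD[K_e]\rangle \cong {\cal S}(W'). $$
\end{Lem}

\proof
We have $H^2(N,\Q)\cong H_1(Y,W;\Q)=0$, so all $\spinc$ structures on
$N\times I$ are torsion. The class $PD[K_e]$ is the restriction of
$PD[e\times I]$. This proves the first statement.

An extension of $\s$ over $N\times I$ restricts to a structure
${\mathfrak t}$ as required, and to an element of ${\cal S}(W')$. The
structure ${\mathfrak t}$ is unique, because a generator of
$H^2(T,Z)\cong\Z$ changes $\langle c_1,\hat F_e\rangle$ by $2q_e$. Every
element of ${\cal S}(W')$ arises, since $H^2(N)\to H^2(N')$ is onto.
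Finally, $H^2(T,Z')\cong\Z$ has a generator which restricts to $PD[K_e]$
on $Z$ and vanishes on $\hat F_e$. This identifies the fibers of the map.
\endproof

\subsection{The Floer complexes}

We use coefficients in $\Lambda_W=\F[H_1(W)]$, twisted by the homomorphism
\begin{equation}\label{twist}
H_2(Z)\to H_1(W), \qquad S\mapsto [S\cap\partial W].
\end{equation}
Equivalently, the variables of $\Lambda_W$ record intersection numbers
with a system of meridians of $W$. We have
$\Lambda_{W'}=\Lambda_W[t,t^{-1}]$, where $t$ corresponds to the meridian
of $K_e$.

Put basepoints $w_a,z_a$ on each $K_a$, and one free basepoint away from
$L$, which holomorphic discs are not allowed to cross. Set
$$ R_a=\F[U_a,V_a]/(U_aV_a), \qquad R=\bigotimes_{a\in\ba} R_a. $$
Let $CFL(W,\ba)$ be the link Floer complex \cite{OS2} of $(Z,L)$ in the
$\spinc$ structures ${\cal S}(W)$. It is a finitely generated free
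complex over $\Lambda_W\otimes R$.

A generator $x$ determines a relative $\spinc$ structure
$\underline{\s}(x)$ on the link exterior, and Alexander gradings
$$ A_a(x)=\frac{1}{2q_a}\langle c_1(\underline{\s}(x)),F_a\rangle . $$
Here $c_1$ is taken relative to the translation invariant trivialization
on the boundary tori. Since the ambient $\spinc$ structures are torsion,
$A_a$ does not depend on the choice of $F_a$. Modulo $\Z$ it equals
$\langle c_1({\mathfrak t}),\hat F_a\rangle/2q_a$, for any extension
${\mathfrak t}$ of the ambient structure over the trace. By Lemma
\ref{spin}, it is therefore an integer. The variables $U_a$ and $V_a$
have $A_a$-grading $-1$ and $+1$.

Reversing $a$ exchanges $U_a$ with $V_a$ and changes the sign of $A_a$.
It shifts the ambient $\spinc$ structure by $\pm PD[K_a]$, which preserves
${\cal S}(W)$.

\begin{Def}
Let $P_a$ be the two-term complex of graded $R_a$-modules
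$$ R_a\longrightarrow \F[V_a,V_a^{-1}] $$
given by inverting $V_a$. Let $C(W,\ba)$ be the part of
$$ CFL(W,\ba)\otimes_R \bigotimes_{a\in\ba}P_a $$
in which all the Alexander gradings are zero, and let $\HH(W,\ba)$ be its
homology. The system $(W,\ba)$ is admissible if $\HH(W,\ba)\neq 0$.
\end{Def}

When $\ba$ is empty, $\HH(W,\emptyset)$ is the twisted group
$\widehat{HF}(Z,{\cal S}(W);\Lambda_W)$.

\section{The exact triangles}

In this section we prove three rules for admissibility. Together with
the dimension count of Section 4, they are all that we need from the
complexes $C(W,\ba)$.

\subsection{Adding and removing an arc}

We use the mapping cone formula of Ozsv\'ath and Szab\'o \cite{OS3}, in
the general form proved by Zemke (\cite{Ze}, Theorem 1.1 and Sections
1.2--1.4). Let $K$ be a knot with framing $\lambda$ in a closed manifold
$Z$, and let $L$ be a link in its complement. Let $U,V$ be the variables
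of $K$, with $UV=0$. The formula states that the link Floer complex of
$(Z_\lambda(K),L)$, with one additional free basepoint, is homotopy
equivalent over the variables of $L$ to the completed cone of
\begin{equation}\label{cone}
v+h: CFL(Z,L\cup K)\longrightarrow V^{-1}CFL(Z,L\cup K).
\end{equation}
The map $v$ is localization at $V$. The map $h$ is localization at $U$,
followed by a homotopy equivalence. The formula comes from an equivalence
between systems of $\beta$-curves, so it holds with any twisted
coefficients, which can be carried by the $\alpha$-curves.

When $\lambda$ is the rational longitude and the linking numbers vanish,
the equivalence and the maps $v,h$ preserve the Alexander gradings of
$L$, and $v,h$ preserve that of $K$. The part of (\ref{cone}) in which the
latter is zero computes the $\spinc$ structures whose first Chern class
vanishes on the capped Seifert surface.

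\begin{Pro}\label{pencil}
Suppose given a marked system $(W,\ba)$ and an arc $e$. There are
complexes $A$ and $B$, with $H_*(B)\cong\HH(W,\ba)^{\oplus 2}$, and chain
maps $v,h:A\to B$, which fit into exact triangles
$$ \begin{array}{l}
\cdots\to H_*(A)\stackrel{v_*}{\longrightarrow}H_*(B)\to
\HH(W,\ba\cup e)\to\cdots \\[2mm]
\cdots\to H_*(A)\stackrel{h_*}{\longrightarrow}H_*(B)\to
\HH(W,\ba\cup -e)\to\cdots \\[2mm]
\cdots\to H_*(A)[t^{\pm1}]\stackrel{v_*+th_*}{\longrightarrow}
H_*(B)[t^{\pm1}]\to \HH(W',\ba)^{\oplus 2}\to\cdots
\end{array} $$
\end{Pro}

\proof
Take (\ref{cone}) for $K=K_e$, with coefficients in $\Lambda_W$ and in
the $\spinc$ structures ${\cal S}(W)$. Tensor it with the $P_a$ for
$a\in\ba$, and keep the part in which all Alexander gradings, including
$A_e$, are zero. Call the source $A$ and the target $B$. They are
finitely generated over $\Lambda_W$, so completions play no role.

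Inverting $V_e$ and fixing $A_e=0$ amounts to forgetting $z_e$ and keeping
$w_e$ as a second free basepoint. The other Alexander gradings are not
affected, since the linking numbers vanish. A second free basepoint
doubles the complex, so $H_*(B)\cong\HH(W,\ba)^{\oplus2}$.

The cone of $v$ is $C(W,\ba\cup e)$ by definition. The cone of $h$ is
equivalent to the cone of localization at $U_e$, which is
$C(W,\ba\cup-e)$. This gives the first two triangles.

By Lemmas \ref{top} and \ref{spin}, the cone of $v+h$ computes two copies
of $C(W',\ba)$ with $t=1$. Now include the variable $t$. Since the
meridian of $K_e$ bounds a disc in $Z$, we can remove $t$ from the
differentials of $A$ and $B$ by rescaling generators. It remains only as
a relative weight of $v$ and $h$. The class $\hat F_e$ corresponds to
$q_e$ triangles counted by $h$ minus $q_e$ triangles counted by $v$, and
it meets the meridian $q_e$ times. Hence, after a further rescaling, the
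map is $v+th$. This gives the third triangle.
\endproof

\begin{Cor}\label{add}
If neither $(W,\ba\cup e)$ nor $(W,\ba\cup-e)$ is admissible, then
$$ \dim_\F\HH(W',\ba)=\dim_\F\HH(W,\ba). $$
In particular, an admissible system has an admissible extension by any
arc.
\end{Cor}

\proof
Both $v_*$ and $h_*$ are isomorphisms. Hence $v_*+th_*$ is injective, and
$H_*(B)$ maps isomorphically onto its cokernel.
\endproof

\begin{Cor}\label{remove}
If $(W,\ba\cup e)$ is admissible and $(W,\ba\cup-e)$ is not, then
$(W,\ba)$ is admissible.
\end{Cor}

\proof
The map $h_*$ is an isomorphism. If $H_*(B)$ were zero, so would be
$H_*(A)$, and then $\HH(W,\ba\cup e)$ would vanish.
\endproof

\subsection{Coherent discs}

Let $H=N\setminus\nu(\ba)$. A properly embedded disc $\Delta\subset H$ is
{\em coherent} if its boundary meets the annuli $\partial\nu(a)$ in a
total of $n\geq1$ spanning arcs and, for one orientation of $\Delta$, runs
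along all of them in the direction of $a$.

\begin{Pro}\label{disc}
An admissible system has no coherent disc.
\end{Pro}

\proof
Suppose that $\Delta$ is coherent, and that its boundary runs $n_a\geq0$
times along $a$. Double $\Delta$ along the $n$ arcs
$\partial\Delta\cap\partial N$. We obtain an oriented surface $S$ in the
exterior of $L$, with
$$ \chi(S)=2-n, \qquad \partial S=\sum_a n_a\lambda_a . $$

We use the adjunction inequality for link Floer homology \cite{OS4} at
the level of generators. By Sections 4 and 5 of \cite{J2}, the link
exterior, with meridional sutures, has an admissible Heegaard diagram
adapted to $S$ in which every generator satisfies
$$ \langle c_1(\underline{\s}(x)),S\rangle\leq n-\chi(S). $$
The left hand side is $2\sum_a n_aA_a(x)$. Thus, with any twisted
coefficients, the homology $\widehat{HFL}$ of the complex with all
$U_a=V_a=0$ is supported in the gradings
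\begin{equation}\label{adj}
\sum_a n_aA_a\leq n-1 .
\end{equation}

The kernel and the cokernel of the differential of $P_a$ are
$$ U_a\F[U_a] \qquad\hbox{and}\qquad \F[V_a,V_a^{-1}]/\F[V_a]. $$
Both lie in gradings $A_a\leq-1$, and both are filtered by submodules
with one-dimensional quotients on which $U_a$ and $V_a$ act by zero.
Since $CFL(W,\ba)$ is free and finitely generated, $C(W,\ba)$ is a finite
iterated extension of acyclic complexes and of complexes which compute
$\widehat{HFL}$ in gradings with $A_a\geq1$ for all $a$. In these gradings
$\sum n_aA_a\geq n$, so the latter complexes are acyclic too, by
(\ref{adj}). Hence $\HH(W,\ba)=0$.
\endproof

\section{The branching}

Let $W_0\subset Y$ be a handlebody and let $M=Y\setminus{\rm int}\,W_0$.
By a {\em decomposition} of $M$ we mean a presentation of
$M/\partial M$ as a finite union of polyhedra, with faces glued in pairs,
whose only vertex $*$ is the image of $\partial M$. A polyhedron is a
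3-ball with its boundary divided into polygons. When $W_0$ is a ball,
this is a cell decomposition of $Y$ with one vertex. When $W_0$ is the
neighbourhood of a knot, it is an ideal decomposition of the knot
complement.

The edges $e_1,\ldots,e_k$ are arcs in $M$, and their exterior is a
handlebody. A {\em marking} $\sigma$ orients some of them and declares
the others level. It thus determines a marked system. By Proposition
\ref{disc}, applied to the faces, an admissible marking is a branching.

\begin{Pro}\label{count}
If no nontrivial marking is admissible, then
$$ \dim_\F\HH(W_0,\emptyset)=|H_1(Y)|. $$
\end{Pro}

\proof
Set $W_j=W_{j-1}\cup\nu(e_j)$. Neither of the systems $(W_{j-1},\pm e_j)$
is admissible, since otherwise Corollary \ref{add} would extend it to a
nontrivial admissible marking. By the same Corollary, all the groups
$\HH(W_j,\emptyset)$ have the same dimension.

The handlebody $W_k$ is one side of a Heegaard splitting, say of genus
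$g$. The double of the other side is $\#^g S^1\times S^2$, and
${\cal S}(W_k)$ consists of its torsion $\spinc$ structure. Its second
homology has a basis of doubled meridian discs. The map (\ref{twist})
sends them to classes $b_1,\ldots,b_g\in H_1(W_k)$, which present
$H_1(Y)$ and are therefore independent.

In the standard diagram for $\#^gS^1\times S^2$, the twisted complex is
the Koszul complex of the elements $1+t^{b_i}$ of $\Lambda_{W_k}$. They
form a regular sequence, so the homology is $\F[H_1(Y)]$.
\endproof

\begin{The}\label{branching}
Suppose that one of the following holds.

(a) $W_0$ is a ball and $Y$ is not an L-space.

(b) $W_0$ is the neighbourhood of a knot $K\subset S^3$, and the nonzero
coefficients of $\Delta_K$ do not form an alternating sequence of $\pm1$'s.

\noindent Then every decomposition of $M$ has a nontrivial admissible
marking. In particular, it has a nontrivial branching.
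\end{The}

\proof
We show that the equality of Proposition \ref{count} fails.

In case (a) we have $Z=Y\#-Y$, and ${\cal S}(W_0)$ consists of the
structures $\s\#\s$. The K\"unneth formula and duality give
$$ \dim\HH(W_0,\emptyset)=
\sum_{\s}\bigl(\dim\widehat{HF}(Y,\s)\bigr)^2 . $$
Each term is at least one, and some term is larger.

In case (b) write $W_0$ as the union of a ball and $\nu(e)$, so that
$K_e$ is the slice knot $J=K\#-K$ in $S^3$. In Proposition \ref{pencil}
we then have $H_*(B)=\F^2$, while $A$ consists of two copies of the
complex $\hat A_0(J)$ of \cite{OS3}. If $H_*(\hat A_0(J))$ is not
one-dimensional, the third triangle shows that $\HH(W_0,\emptyset)$ has
infinite dimension, and we are done.

Suppose that it is one-dimensional. Then $H_*(A_0^+(J))$ is a single
tower. Since $J$ is slice, $v:A_0^+(J)\to B^+(J)$ is an isomorphism on the
towers \cite{Ra}, so its kernel $C\{i<0,\,j\geq0\}$ is acyclic. The Euler
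characteristic of this kernel is $\sum_{j>0}jc_j$, where
$\Delta_K(t)^2=\sum c_jt^j$ and $\Delta_K$ is symmetric with
$\Delta_K(1)=1$.

Expand $\Delta_K(t)/(1-t)=\sum\tau_jt^j$ in increasing powers of $t$. By
symmetry, $\tau_{-1-j}=1-\tau_j$. Computing the coefficient of $t^{-1}$ in
$\Delta_K(t)^2/(1-t)^2$ in two ways, we obtain
$$ 0=\sum_{j>0}jc_j=\sum_j\tau_j(1-\tau_j). $$
No term on the right is positive, so each $\tau_j$ is $0$ or $1$. The
coefficients of $\Delta_K$ are the differences $\tau_j-\tau_{j-1}$, and
this contradicts (b).
\endproof

\begin{Cor}
If a rational homology sphere has a one-vertex cell decomposition with no
nontrivial branching, then it is an L-space.
\end{Cor}

\section{The lamination}

A branching is {\em bipolar} if, around each face which contains an
oriented edge, the direction of the oriented edges changes exactly twice.
This is automatic for triangulations. In this section we fix a nontrivial
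admissible marking $\sigma$ which is bipolar.

Consider a face with an oriented edge. Its boundary consists of a
{\em bottom} and a {\em top}, each a corner or a run of level edges, and of
two {\em sides} directed from the bottom to the top. We are going to
match the two sides in a way that is consistent around every polyhedron.

\subsection{Splitting the faces}

Suppose that finitely many points are marked in the interiors of the
oriented edges, dividing them into oriented {\em segments}. A {\em node}
of a side is what separates two consecutive segments on it: a marked
point, a corner, or a run of level edges. We represent a run by one of
its corners. A {\em rung} is an arc across a face, joining a node of one
side to a node of the other.

\begin{Def}
A stage is a finite set of marked points and rungs, with the following
properties.

(i) In each face the rungs are disjoint and end at distinct nodes.

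(ii) The union $\Gamma$ of the vertex, the level edges, the marked points
and the rungs is connected.

(iii) The handlebody $W_0\cup\nu(\Gamma)$ and the segments form an
admissible system.
\end{Def}

The empty set is a stage, since $\sigma$ is admissible.

\begin{Lem}\label{rung}
Suppose given a stage, and a node $p$ of a face $f$ at which no rung of
$f$ ends. Then there is a larger stage in which a rung of $f$ ends at $p$.
\end{Lem}

\proof
Cut $f$ along its rungs, and let $Q$ be the piece that contains $p$. The
side of $Q$ opposite to $p$ contains segments $s_1,\ldots,s_n$, in
increasing order, with $n\geq1$. Let $q_j$ be the node between $s_j$ and
$s_{j+1}$, let $q_0$ be the start of $s_1$, and let $q_n$ be the end of
$s_n$. Draw arcs $d_0,\ldots,d_n$ in $Q$, with disjoint interiors, joining
$p$ to $q_0,\ldots,q_n$. By Corollary \ref{add} we can extend our system by
all these arcs, so that it stays admissible.

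Apply Proposition \ref{disc} to the pieces of $Q$. The lowest piece shows
that $d_0$ points towards $p$, and the highest shows that $d_n$ points
away from $p$. Let $T_j$ be the piece bounded by $d_{j-1}$, $s_j$ and
$d_j$, up to level edges. It shows that, if $d_{j-1}$ is level or points
away from $p$, then $d_j$ points away from $p$. Hence there is an index
$m\geq1$ such that $d_j$ points towards $p$ for $j<m$ and away from $p$ for
$j>m$, while $d_m$ is level or points away from $p$.

Now remove $d_n,\ldots,d_{m+1}$, in this order. At each step, reversing
$d_j$ would make $T_j$ coherent, so the system stays admissible by
Corollary \ref{remove}. Remove $d_0,\ldots,d_{m-2}$ in the same way, using
$T_{j+1}$ for $d_j$.

\noindent{\bf Case 1.} The arc $d_m$ is level. Then $0<m<n$, and $q_m$ is a
node with no rung. Reversing $d_{m-1}$ would make $T_m$ coherent, so we can
remove $d_{m-1}$ as well. What remains is a stage with the new rung $d_m$.

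\noindent{\bf Case 2.} The arc $d_m$ points away from $p$. Reversing $s_m$
would make $T_m$ coherent, so we can remove $s_m$. Choose a point $r$ in
the interior of $s_m$ and an arc $\rho$ in $T_m$ from $p$ to $r$. Push a
finger of the handlebody from $p$ along $\rho$. The two halves of $T_m$
then give isotopies from $d_{m-1}$ and $d_m$ to the two halves of $s_m$,
with their orientations. Thus our admissible system is isotopic to the
one obtained from the original stage by adding the marked point $r$ and
the rung $\rho$.
\endproof

\subsection{Passing to the limit}

Apply Lemma \ref{rung} repeatedly, treating the nodes in the order in
which they appear. In the union of the resulting stages every node has a
rung. So, in each face, the rungs give an order preserving bijection
between the nodes of the two sides.

For an oriented edge $e$, let $C_e$ be the set of initial segments of its
ordered set of marked points, including the empty set and the whole set.
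We call these {\em cuts}. Give the marked points positive weights with
finite sum, and send each cut to its total weight. This identifies $C_e$
with a nonempty compact subset of an interval, which we place in the
interior of $e$. The bounded gaps of $C_e$ correspond to the marked points.

The cuts in the set of nodes of a side form the disjoint union of the
sets $C_e$ along that side. The rungs therefore give an order preserving
homeomorphism between these compact subsets of the two sides. Regard the
face as a square and join corresponding points by straight arcs. We
obtain a co-oriented lamination of the 2-skeleton, and hence a
one-dimensional lamination on the boundary sphere of each polyhedron.

\begin{Lem}\label{closed}
On the boundary sphere of a polyhedron, each leaf meets each edge in at
most one point. In particular, each leaf is a circle.
\end{Lem}

\proof
Suppose that an arc of a leaf joins two cuts $\kappa<\kappa'$ on an edge
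$e$ of the sphere. By a point above a cut we mean a marked point which is
not in it, or the terminal vertex of its edge.

If there is a least point above $\kappa$, the same holds for the next cut
along the leaf, and the two least points are joined by a path of rungs
and level edges. If there is none, the marked points sufficiently close
above $\kappa$ are joined by rungs to marked points close above the next
cut. In either case we can follow the leaf through finitely many faces.
Since some marked point lies between $\kappa$ and $\kappa'$, we obtain a
path of rungs and level edges on the sphere, joining points $p,p'$ of $e$
with
$$ \kappa<p<\kappa'<p' . $$

This path belongs to a finite stage. It contains an embedded arc which
meets $e$ exactly in its two distinct endpoints. Together with the part of
$e$ between them, this arc forms a simple closed curve on the sphere. The
curve contains at least one segment, and all its segments have the same
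direction. It bounds a disc inside the polyhedron, which gives a coherent
disc for that stage. This contradicts Proposition \ref{disc}.
\endproof

\begin{The}\label{lamination}
Let $\sigma$ be a nontrivial admissible bipolar marking. Then the interior
of $M$ contains a co-oriented lamination $\LL$ which meets every oriented
edge, always positively, misses the level edges, and meets each polyhedron
in discs. It has no compact leaf, and its complement is connected.

In particular, under either hypothesis of Theorem \ref{branching}, every
decomposition of $M$ into tetrahedra has a nontrivial branching with such
a lamination.
\end{The}

\proof
By Lemma \ref{closed}, the leaves on the boundary of a polyhedron fall
into finitely many closed families of parallel circles, one for each
cyclic sequence of crossings that occurs. Cap each family with parallel
discs. The discs fit together across the faces and around the edges, and
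define $\LL$.

A compact leaf would be a closed co-oriented surface with positive
intersection number with some edge. This is impossible, since
$H_1(M,\partial M;\Q)=0$.

Every component of the complement meets $\partial M$ or contains a bounded
gap of some $C_e$. A rung gives a complementary strip which joins the gaps
or corners that correspond to its ends. The complement is therefore
connected, by property (ii) of the stages.
\endproof

\section{The taut foliation}

From now on $W_0$ is a ball, and we regard $\LL$ as a lamination of $Y$.
Let $\Omega$ be the path completion of $Y\setminus\LL$. Its boundary is
$R_+\cup R_-$, where the co-orientation points out of $\Omega$ along $R_+$
and into $\Omega$ along $R_-$.

\subsection{The complementary region}

To a bipolar branching $\sigma$ we attach a linear system over $\Q$, with
an unknown $x_e$ for each edge and an equation for each face. Level edges
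are given auxiliary directions, and $x$ is extended additively to paths of
level edges. A face $f$ whose edges are all level gives the equation
$x(\partial f)=0$. For any other face, let $a$ and $b$ be the first oriented
edges of its two sides, and let $w$ be its bottom, directed from the start
of $a$ to the start of $b$. The equation is
\begin{equation}\label{lin}
x_a=x(w)+x_b .
\end{equation}
The {\em obvious} solutions are those which vanish on the level edges and
are constant on the oriented edges.

\begin{Def}
A branching $\sigma$ is regular if it is bipolar, and the linear systems
of $\sigma$ and of the reversed branching $-\sigma$ have only the obvious
solutions.
\end{Def}

\begin{Lem}\label{product}
If the marking $\sigma$ of Theorem \ref{lamination} is regular, then
$H_1(\Omega,R_\pm;\Q)=0$.
\end{Lem}

\proof
We build $\Omega$ from $R_+$ by adding the pieces into which $\LL$ cuts the
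cells. Among the pieces of edges, the bounded gaps and the terminal
pieces have a free end on $R_-$ and create no cycles. The others are the
level edges, which are loops at $*$, and the initial pieces $\gamma_e$ of
the oriented edges, which run from $*$ to $R_+$.

A piece of a face is a disc, attached along all of its boundary or along
all but one arc in $R_-$. A piece of a polyhedron is a ball, attached
along a connected part of its boundary. Neither adds a generator to the
first relative homology. Thus $H_1(\Omega,R_+;\Q)$ is generated by the
level edges and by the classes $\gamma_e-\gamma_{e_0}$, for a fixed
oriented edge $e_0$.

Given a linear functional on this group, let $x_e$ be its value on the
generator that corresponds to $e$. The level faces give $x(\partial f)=0$,
and the bottom pieces of the other faces give (\ref{lin}). So $x$ is an
obvious solution with $x_{e_0}=0$, and the functional vanishes. Reversing
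the co-orientation gives the result for $R_-$.
\endproof

\subsection{Filling the complement}

We use three results on a connected, irreducible, balanced sutured
manifold $G$.
\begin{itemize}
\item If $H_1(G,R_-(G))$ is finite, its order is the Euler characteristic
of the sutured Floer homology of $G$, up to sign \cite{FJR}.
\item If the sutured Floer homology is nonzero, then $G$ is taut
(\cite{J1}, Proposition 9.18).
\item If $G$ is taut, it has a co-oriented foliation, tangent to
$R_\pm(G)$, which restricts to a suspension on each sutural annulus. Every
leaf meets a closed transversal or a transversal with ends on $\partial G$
(\cite{Ga}, Section 4).
\end{itemize}

\begin{The}\label{foliation}
Let $Y$ be an irreducible rational homology sphere with a one-vertex cell
decomposition. If some nontrivial admissible marking is regular, then $Y$
has a co-oriented taut foliation.

In particular, if all nontrivial branchings of the decomposition are
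regular, then $Y$ has a co-oriented taut foliation if and only if it is not
an L-space.
\end{The}

\proof
Take $\LL$ and $\Omega$ as above. All but finitely many pieces of $\Omega$
are products. As in \cite{GO}, we can write
$$ \Omega=G\cup_{\partial F\times I}(F\times I), $$
where $G$ is a compact connected sutured manifold, and $F$ is a surface with
compact boundary and no compact components. No component of $R_\pm(G)$ is
closed, since $\LL$ has no compact leaf.

By excision and Lemma \ref{product} we have $H_1(G,R_\pm(G);\Q)=0$. Duality
then gives $H_*(G,R_\pm(G);\Q)=0$ in all degrees. In particular, $G$ is
balanced, $\partial G$ is connected, and $H_2(G,\Q)=0$. Write
$G=G_0\#Y_1$, with $G_0$ irreducible and $Y_1$ closed, and correspondingly
$Y=Y_0\#Y_1$. The manifold $G_0$ has the same homological properties as $G$.
By the three results above, it has a foliation of the kind described there.

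This foliation assigns a homeomorphism of $I$ to each component of
$\partial F$. In a connected noncompact surface, the boundary loops are
part of a free basis of the fundamental group. The assignment therefore
extends to a foliation of $F\times I$, transverse to the intervals. Together
with $\LL$, these foliations form a co-oriented $C^0$ foliation of $Y_0$,
whose leaves can be taken smooth \cite{Ca2}.

A compact leaf cannot lie in $\LL$. It cannot meet $F\times I$, where it
would cover a noncompact surface. If it lay in the interior of $G_0$, it
would bound a compact region there, since $H_2(G_0,\Q)=0$. A transversal
could then cross it at most once, contrary to the third result above. So
there is no compact leaf, and the foliation is taut. By Novikov's theorem
$Y_0$ is not $S^3$. Since $Y$ is irreducible, we have $Y=Y_0$.

The last statement follows from Theorem \ref{branching}, together with the
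fact that L-spaces have no co-oriented taut foliations \cite{OS1},
\cite{Bo}, \cite{KR}.
\endproof

\begin{Rem}{\em
The hypothesis of the last statement is a finite combinatorial condition.
As an illustration, take a Seifert fibered rational homology sphere with
the standard spine
$$ \langle x,y,z,h \mid x^p=h,\ y^q=h,\ z^r=h,\ xyz=h\rangle,
\qquad p,q,r\geq2 . $$
Up to reversal, the only nontrivial branching makes all four edges
positive, and the first three faces show that it is regular. We recover
the theorem of \cite{LS} for these manifolds without computing their Floer
homology. For $(p,q,r)=(2,3,5)$ there is no taut foliation, so a regular
branching need not be admissible.
}\end{Rem}

\begin{Rem}\label{gap}{\em
Admissibility does not imply regularity. Take a one-vertex triangulation
of $S^3$ with an edge $e$ knotted as the figure eight. The proof of Theorem
\ref{branching}(b) shows that $v_*$ is not an isomorphism for this edge. By
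Corollary \ref{add}, there is an admissible marking in which $e$ is
oriented. It cannot be regular, since $S^3$ has no taut foliation. To obtain
taut foliations on all irreducible non-L-spaces by this method, one would
have to choose the decomposition so that some admissible marking is
regular, or show that the contributions of the irregular ones cancel. We
have not been able to do either in general.
}\end{Rem}

\end{document}
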